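\documentclass[11pt,oneside]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,mathtools}
\usepackage[top=28mm,right=30mm,bottom=28mm,left=30mm]{geometry}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newcommand{\eps}{\varepsilon}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\frakp}{\mathfrak{p}}
\newcommand{\al}{\mathrm{al}}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}

\title[Uniform expansion: polynomial bounds and a counterexample]{Uniform expansion in finite groups of Lie type: polynomial bounds and a counterexample}
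\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that all Cayley graphs of the finite simple groups $G(p^k)$ of bounded rank have expansion $\gg(\delta/k)^C$, for all $k$ at once, provided $p$ avoids a set containing at most $X^\delta$ of the primes up to $X$. The previous bound, due to Becker and Breuillard, was exponentially small in $1/\delta$ and required $k$ to be bounded. We also strengthen their dimension zero theorem. The dependence on $k$ cannot be removed: the uniform expansion conjecture is false in every characteristic if generating sets of unbounded size are allowed. Our main tool shows that logarithmic girth implies expansion in bounded rank, and gives super-strong approximation modulo prime ideals in positive characteristic.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Bourgain and Gamburd \cite{BG} proved that Cayley graphs of $\SL_2(p)$ with logarithmic girth are expanders. Their method has since been carried over to random generators of finite simple groups of Lie type of bounded rank \cite{BGGT}, and to reductions of a fixed Zariski-dense group in characteristic zero \cite{SGV}. Less is known about the worst generating set, a question that goes back to Lubotzky and Weiss \cite{LW}.

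Say that a subset $A\ni1$ of a finite group $G$ is \emph{$\eps$-expanding} if
\begin{equation}\label{expand}
|AB|\ge(1+\eps)|B|\qquad\text{for all }B\subset G\text{ with }|B|\le|G|/2 .
\end{equation}
A tuple $S$ is $\eps$-expanding if $\{1\}\cup S\cup S^{-1}$ is, and the group $G$ is $\eps$-expanding if all its generating sets $A\ni1$ are. The \emph{uniform expansion conjecture}, in the form stated in \cite[\S1]{BB2} after \cite{ICM}, asserts that every finite simple group of Lie type $G(q)$ of rank at most $r$ is $\eps(r)$-expanding.

Breuillard and Gamburd \cite{BrG} obtained uniform expansion for $\SL_2(p)$ outside a set of primes of density zero. The strongest results to date are two theorems of Becker and Breuillard \cite[Theorems 1.1 and 1.2]{BB2}. The first says that, for given $r$, $k_0$ and $\delta$, the groups $G(p^k)$ with $k\le k_0$ are $\eps$-expanding after at most $X^\delta$ of the primes up to $X$ are discarded. Their bound is $\log\eps^{-1}\ll_{r,k_0}1+\delta^{-1}$ \cite[Remark 3.10]{BB2}. The second says that each $G(q)$ has $O_{r,\delta}(q^\delta)$ conjugacy classes of generating pairs that are not $\eps(r,\delta)$-expanding.

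In this paper we strengthen both theorems. In the first, a single set of primes now serves all $k$, and the exponential loss becomes polynomial.

\begin{thm}[uniform expansion mod $p$]\label{primes}
For every $r$ there is $C=C(r)$ with the following property. For every $\delta\in(0,1)$ there is a set $\calP$ of primes, with $\#\{p\in\calP\mid p\le X\}\le X^\delta$ for all $X\ge1$, such that for all $p\notin\calP$ and all $k\ge1$, every finite simple group $G(p^k)$ of Lie type of rank at most $r$ is $\eps$-expanding with
$$\eps=C^{-1}(\delta/k)^{C}.$$
\end{thm}

In the second, the exceptions are counted over all fields together.

\begin{thm}[dimension zero over all fields]\label{dim0}
For every $r$ and $m\ge2$ there is $C=C(r,m)$ with the following property. Let $\delta\in(0,1)$ and $X\ge1$. Among all finite simple groups $G(q)$ of Lie type with rank at most $r$ and $q\le X$, the total number of conjugacy classes of generating $m$-tuples that are not $C^{-1}\delta^C$-expanding is at most $X^\delta$.
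\end{thm}

The conjecture would make $\eps$ in Theorem \ref{primes} independent of $k$. This is impossible, whichever primes are discarded. Write $\omega(k)$ for the number of distinct prime factors of $k$.

\begin{thm}[failure of uniform expansion]\label{false}
Let $G(p^k)$, $k\ge2$, be a finite simple group of untwisted Lie type. If $G(p^k)$ is $\eps$-expanding, then $\eps\le\sqrt{27/\omega(k)}$. In particular the uniform expansion conjecture, as stated above, fails for the groups $\PSL_2(p^k)$ with any one fixed prime $p$.
\end{thm}

The positive results come from a criterion that holds with no exceptions. For a finite tuple $S$ in a group, put
$$\Delta_S=\sum_{s\in S}(2-s-s^{-1}),\qquad \mu_t=\mu_t^S=e^{-t\Delta_S}\delta_1 .$$
Thus $\mu_t$ is the law at time $t$ of the continuous-time random walk. For a finite group $G$, let $\lambda(G,S)$ be the least eigenvalue of $\Delta_S$ on functions of mean zero. The Bourgain--Gamburd method normally requires a bound on $\mu_t(H)$ for every proper subgroup $H$. We show that the trivial subgroup is enough.

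\begin{thm}[expansion from the return probability]\label{crit}
For every $r$ there is $C=C(r)$ with the following property. Let $G$ be a finite quasisimple group such that $G/Z(G)$ is of Lie type of rank at most $r$, and let $S$ generate $G$. Then $\lambda(G,S)\ge C^{-1}(\log|G|)^{-C}$. Moreover, if $0<L\le t$ and $\mu_t(1)\le e^{-L}$, then
$$\lambda(G,S)\ge C^{-1}\,\frac Lt\Big(\frac{L}{\log|G|}\Big)^{C}.$$
\end{thm}

The first bound is known for simple groups, by the diameter bounds of \cite{BGT,PS}. The second has the following consequences.

\begin{cor}[girth implies expansion]\label{girth}
In the setting of Theorem \ref{crit}, let $a,b\in G$ have length at most $\ell$ in $S$, and suppose that they satisfy no non-trivial relation of length at most $g$, where $\ell,g\ge1$. Then $\lambda(G,S)\gg_r\ell^{-2}(g/\log|G|)^C$.
\end{cor}

\begin{cor}[super-strong approximation modulo primes]\label{ssa}
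Let $F$ be a global field of any characteristic, let $\GG\le\GL_d$ be a simply connected absolutely almost simple $F$-group, and let $S$ be a finite set generating a Zariski-dense subgroup $\Gamma\le\GG(F)$. Then $\lambda(\GG(\FF_\frakp),S)$ is bounded away from zero over all primes $\frakp$ of good reduction for which $\Gamma\to\GG(\FF_\frakp)$ is onto.
\end{cor}

\medskip
\noindent{\bf Remarks.} (a) We do not remove the exceptional primes, nor the dependence of $\eps$ on $\delta$. The generating sets behind Theorem \ref{false} have at least $\omega(k)$ elements. So the conjecture remains open over prime fields and, more generally, for generating sets of bounded size. Theorem \ref{crit} reduces these cases to the single estimate $\mu_{\log|G|}(1)\le|G|^{-c}$.

(b) The new ingredient in Theorem \ref{crit} is Proposition \ref{subgroups}, which bounds $\mu_t(H)$ in terms of $\mu_t(1)$ in any primitive action with short irredundant bases. It treats subfield subgroups and all other maximal subgroups alike. It replaces the anti-concentration bounds on subvarieties from \cite{BB1} that are used in \cite{BB2}.

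(c) Three ideas in Section \ref{bad} are taken from earlier work. The use of the uniform Tits alternative together with an effective Nullstellensatz comes from \cite{BrG}. The remark that boundedly many equations suffice, and the passage to generic points, come from \cite[Lemma 2.3 and \S4]{BB2}. The large minimal generating sets used for Theorem \ref{false} are known \cite{WS,Ha}; what we add is that they do not expand.

(d) By strong approximation \cite{Wei,Pi}, the surjectivity in Corollary \ref{ssa} holds for all but finitely many $\frakp$ if, for instance, $F$ has characteristic $>3$ and is generated by the traces of $\mathrm{Ad}\,\Gamma$. In positive characteristic the corollary was known under restrictions on the degree of $\frakp$ \cite{Bra,LSG}, and the case of all prime ideals is left open in \cite[\S1, Remark (g)]{BB2}. Unlike \cite{Bra,LSG}, we do not treat composite moduli.

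(e) We use results of Gill and Liebeck \cite{GL} and of Harper \cite{Ha} that rely on the classification of finite simple groups. We do not consider the semisimple and perfect groups treated in \cite{BB2}.

\medskip
\noindent\emph{Conventions.} We write $f\ll_Y g$ if $f\le Cg$ with $C$ depending only on $Y$. Rank means the rank of the ambient algebraic group, so that $\log q\ll\log|G(q)|\ll_r\log q$. Lengths are word lengths in $S\cup S^{-1}$, and norms use counting measure. We write $F_m$ for the free group of rank $m$ and $K^{\al}$ for an algebraic closure of $K$.

\section{Few relations and bad reduction}\label{bad}

In this section we show that only exponentially many tuples, over all finite fields, have a large return probability at time $t$. We begin with standard facts about the walk.

\subsection{The heat kernel}
In every unitary representation, $\langle\Delta_Sf,f\rangle=\sum_{s\in S}\|sf-f\|^2$. Taking $f=1_B$ with $|B|\le|G|/2$ gives $\lambda(G,S)|B|/2\le2\sum_s|sB\setminus B|$. Hence
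\begin{equation}\label{cheeger}
\text{every set }A\supset S\cup\{1\}\text{ is }\tfrac{\lambda(G,S)}{4|S|}\text{-expanding.}
\end{equation}

The $\mu_t$ are symmetric probability measures with $\mu_t*\mu_u=\mu_{t+u}$ and $\max\mu_t=\mu_t(1)=\|\mu_{t/2}\|_2^2$. If $a,b$ have length at most $\ell$, then $\Delta_{(a,b)}\le2\ell^2\Delta_S$ by the triangle inequality. In a finite group $|G|\mu_t(1)=\tr e^{-t\Delta_S}$, so the min-max principle gives
\begin{equation}\label{compare}
\mu^S_{2\ell^2t}(1)\le\mu_t^{(a,b)}(1).
\end{equation}

Let $\tilde\mu_t$ be the walk on $F_m$ defined by a basis. Its number of steps $N$ is Poisson with mean $2mt$, so the mean of $e^N$ is at most $e^{4mt}$. Therefore
\begin{equation}\label{tail}
\tilde\mu_t\{w\mid|w|>5mt\}\le e^{-t}.
\end{equation}

By Kesten's theorem \cite{Ke}, $\Delta_{(a,b)}\ge4-2\sqrt3>\frac12$ in the regular representation of any group in which $a,b$ are free. The uniform Tits alternative \cite[Theorem 1.1]{Br} provides $N(d)$ such that, over any field, if a finite subset of $\GL_d$ generates a group that is not virtually solvable, then two elements of length at most $N(d)$ are free. (See also \cite[Theorem 1.4]{BB1}.) For such a subset we obtain
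\begin{equation}\label{tits}
\mu_t(1)\le e^{-2\gamma t},\qquad\text{where }\gamma=\gamma(d)=1/(8N(d)^2).
\end{equation}
We call a tuple in $\SL_d$ \emph{$t$-slow} if its walk satisfies $\mu_t(1)>e^{-\gamma t}$.

\subsection{Non-degenerate tuples}
Fix $d,m\ge2$. For the rest of this section, implied constants depend only on $d$ and $m$.

There are $J$ and $e$, depending only on $d$, such that every virtually solvable subgroup of $\GL_d(\QQ^{\al})$ has a subgroup of index at most $J$ that is solvable of derived length at most $e$. This is classical \cite[Chapters 3 and 10]{We}. Indeed the Zariski closure is the product of its identity component and a finite group, and one applies the theorems of Jordan and Zassenhaus.

Let $F'$ be the intersection of all subgroups of index at most $J$ in $F_m$, and let $U$ be the $e$-th derived subgroup of $F'$. The ring $\ZZ[\SL_d^m]$ is Noetherian. So the ideal generated by the entries of the matrices $u(x)-1$, $u\in U$, is generated by finitely many integer polynomials $g_1,\dots,g_l$, which we fix. An $m$-tuple over a field is \emph{non-degenerate} if some $g_i$ does not vanish at it. We record two facts.
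\begin{enumerate}
\item[(N1)] A tuple in $\SL_d(\QQ^{\al})$ that generates a virtually solvable group is degenerate.
\item[(N2)] A tuple that generates a non-abelian finite simple group $G$ with $|G|>J!$ is non-degenerate.
\end{enumerate}
The first holds by the choice of $J$ and $e$. For the second, the composition factors of $F_m/F'$ have order at most $J!$. Hence $F'$ maps onto $G$, and so does $U$ because $G$ is perfect.

\begin{prop}[counting slow tuples]\label{count}
There are $t_0$ and $C_1$, depending only on $d$ and $m$, such that the following holds for every $t\ge t_0$.
\begin{enumerate}
\item[(i)] The set $\calP_t$ of primes $p$ for which $\SL_d(\FF_p^{\al})^m$ contains a non-degenerate $t$-slow tuple has at most $e^{C_1t}$ elements.
\item[(ii)] For each prime $p$, the $t$-slow tuples in $\SL_d(\FF_p^{\al})^m$ that generate an irreducible non-abelian simple group of order $>d!$ form at most $e^{C_1t}$ conjugacy classes under $\GL_d(\FF_p^{\al})$.
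\end{enumerate}
\end{prop}

Put $n=md^2$ and $D=5dmt$. For a set $W\subset F_m$ of words of length at most $5mt$, let $V_W\subset\SL_d^m$ be defined by the equations $w(x)=1$, $w\in W$. Writing inverses as adjugates, we see that $V_W$ is cut out in affine $n$-space by integer polynomials of degree at most $D$ with coefficients of size $e^{O(t)}$. By B\'ezout's inequality \cite{He}, it has at most $D^n$ irreducible components over any algebraically closed field.

For an irreducible subvariety $Z\subset\SL_d^m$ over an algebraically closed field $K$, let $\Gamma_Z\le\SL_d(K(Z))$ be the group generated by its generic point. This is the quotient of $F_m$ by the words that are identically $1$ on $Z$. If $Z'\subset Z$, then $\Gamma_{Z'}$ is a quotient of $\Gamma_Z$.

\begin{lem}\label{few}
Let $t$ be large and let $x\in\SL_d(\FF_p^{\al})^m$ be $t$-slow. There is a set $W$ of at most $n+1$ words of length at most $5mt$ such that $x\in V_W$ and $\Gamma_Z$ is virtually solvable for every component $Z$ of $V_W$, both over $\QQ^{\al}$ and over $\FF_p^{\al}$.
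\end{lem}

\begin{proof}
Let $R$ be the set of words of length at most $5mt$ with $w(x)=1$. By \eqref{tail}, $\tilde\mu_t(R)\ge e^{-\gamma t}-e^{-t}$. For large $t$ this exceeds $2D^ne^{-2\gamma t}$.

Call $Z$ \emph{large} if $\Gamma_Z$ is not virtually solvable. Suppose we have chosen at most $j$ words $W\subset R$ so that all large components of $V_W$, over the two fields, have dimension at most $n-j$. There are at most $2D^n$ such components. By \eqref{tits}, the words that are identically $1$ on a given one have $\tilde\mu_t$-measure at most $e^{-2\gamma t}$. So some $w\in R$ is identically $1$ on none of them.

A large component of $V_{W\cup\{w\}}$ lies in a component of $V_W$. The latter is large as well, so the inclusion is strict by the choice of $w$. Hence the dimension bound drops by one. Starting from $W=\emptyset$, no large component is left after $n+1$ steps.
\end{proof}

\begin{proof}[Proof of Proposition \ref{count}]
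There are only $e^{O(t)}$ sets $W$ of at most $n+1$ words of length at most $5mt$. It is therefore enough to bound the contribution of each by $t^{O(1)}$.

(i) Let $x$ be non-degenerate and $t$-slow, say $g_i(x)\ne0$, and take $W$ from Lemma \ref{few}. Let $f_1,\dots,f_s$ be the equations of $V_W$ together with $1-yg_i$, where $y$ is a new variable. By (N1) they have no common zero over $\QQ^{\al}$.

Koll\'ar's Nullstellensatz \cite{Ko} says that polynomials of degree at most $D\ge3$ in $n+1$ variables with no common zero satisfy $1=\sum h_jf_j$ with $\deg(h_jf_j)\le D^{n+1}$. It applies here once $t$ is large. This identity is a linear system for the coefficients of the $h_j$, of size $t^{O(1)}$ and with integer entries of size $e^{O(t)}$. By Cramer's rule, the ideal generated by the $f_j$ over $\ZZ$ contains an integer $\Theta\ne0$, depending only on $W$ and $i$, with $\log|\Theta|\le t^{O(1)}$. Evaluating at $(x,g_i(x)^{-1})$ shows that $p$ divides $\Theta$. This leaves $t^{O(1)}$ primes for each $W$ and $i$.

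(ii) Let $x$ be as in the statement and let $G=\langle x\rangle$. Take $W$ from Lemma \ref{few} and a component $Z\ni x$ of $V_W$ over $\FF_p^{\al}$. We claim that $\Gamma_Z$ is finite.

The identity component $\mathbb H$ of the Zariski closure of $\Gamma_Z$ is solvable, so it has a non-zero weight space $E$ by the Lie--Kolchin theorem. The group $\Gamma_Z$ permutes the weight spaces, so the stabilizer $\Gamma'$ of $E$ has index at most $d$. Since $G$ is simple of order $>d!$, the group $\Gamma'$ maps onto $G$. By Burnside's theorem, $G$ spans the matrix algebra. Words that are linearly independent at $x$ are linearly independent at the generic point, so $\Gamma'$ spans the matrix algebra too. Thus $E$ is the whole space and $\mathbb H$ consists of scalars. Being connected and contained in $\SL_d$, it is trivial. This proves the claim.

The traces of elements of $\Gamma_Z$ are sums of roots of unity, so every function $\tr w$ is constant on $Z$. An irreducible representation over an algebraically closed field is determined by its traces. Hence $Z$ determines the conjugacy class of $x$, and each $W$ accounts for at most $D^n$ classes.
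\end{proof}

\section{From the return probability to expansion}\label{machine}

\subsection{Non-concentration on subgroups}
Let a finite group $G$ act faithfully and transitively on $\Omega=G/H$, with $|\Omega|\ge2$. A sequence $x_1,\dots,x_j\in\Omega$ is \emph{irredundant} if the pointwise stabilizers $G>G_{x_1}>G_{x_1,x_2}>\dots>G_{x_1,\dots,x_j}$ decrease strictly. A sequence with trivial pointwise stabilizer is a \emph{base}. Every irredundant sequence extends to an irredundant base.

\begin{prop}\label{subgroups}
Suppose that every irredundant base has length at most $I$, an integer. Then for every generating tuple $S$ of $G$ and every $t>0$,
$$\mu_t(H)\le\max\Big\{e^{-t/(4I^3)},\ \big(2\mu_t(1)\big)^{1/(24I^2)}\Big\}.$$
\end{prop}

Call a subset of $\Omega$ \emph{closed} if it is the fixed set $\Fix(M)$ of a subgroup $M\le G$. Intersections and translates of closed sets are closed. The next lemma is an analogue of escape from subvarieties \cite{EMO}.

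\begin{lem}\label{escape}
If $Y\ne\Omega$ is closed, there are at most $I$ elements $w\in G$, each of length less than $I$, such that the sets $wY$ have empty intersection.
\end{lem}

\begin{proof}
A chain $\Omega=Y_0\supsetneq Y_1\supsetneq\dots\supsetneq Y_j$ of closed sets has $j\le I$. Indeed, write $Y_i=\Fix(M_i)$ and pick $x_i\in Y_{i-1}\setminus Y_i$. Then $M_i$ fixes $x_{i+1},\dots,x_j$ but not $x_i$, so $x_j,\dots,x_1$ is irredundant.

Put $Z_j=\bigcap_{|w|\le j}wY$. If $Z_{j+1}=Z_j$, then $Z_j$ is invariant under $S$, hence empty. So the chain $\Omega\supsetneq Z_0\supset Z_1\supset\cdots$ decreases strictly until it becomes empty, which forces $Z_{I-1}=\emptyset$. Choose a minimal family of sets $wY$, $|w|<I$, with empty intersection. Its partial intersections decrease strictly, so it has at most $I$ members.
\end{proof}

\begin{proof}[Proof of Proposition \ref{subgroups}]
Put $\alpha=\mu_t(H)$ and $\theta=t^{-1}\log\alpha^{-1}$. We may assume that $\theta\le1/(4I^3)$, since otherwise the first bound holds.

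\medskip
{\bf Step 1: An almost invariant vector.}
Let $o\in\Omega$ be the coset $H$ and let $f=e^{-t\Delta_S/2}\delta_o$. Then $f\ge0$, $\|f\|_1=1$ and $\|f\|_2^2=\alpha$. The function $\phi(u)=\langle e^{-u\Delta_S}\delta_o,\delta_o\rangle=\mu_u(H)$ is a positive combination of exponentials. It is therefore log-convex, and $\phi(0)=1$. So the unit vector $v=f/\|f\|_2$ satisfies
\begin{equation}\label{energy}
\sum_{s\in S}\|sv-v\|_2^2=-\phi'(t)/\phi(t)\le\theta .
\end{equation}

\medskip
{\bf Step 2: A random sequence is a base.}
Let $\pi=v^2$, a probability measure on $\Omega$. Let $Y\ne\Omega$ be closed, with complement $Y^c$. By Lemma \ref{escape} there is $w$ of length less than $I$ with $\pi(wY^c)\ge1/I$. By \eqref{energy},
$$\pi(Y^c)^{1/2}\ge\pi(wY^c)^{1/2}-\|w^{-1}v-v\|_2\ge I^{-1/2}-I\sqrt\theta\ge\tfrac12I^{-1/2}.$$
Now draw points independently from $\pi$. As long as their pointwise stabilizer is non-trivial, its fixed set is not $\Omega$, so the next point makes the stabilizer smaller with probability at least $1/(4I)$. This can happen at most $I$ times. The expected number of points needed to reach a base is thus at most $4I^2$. Put $n=8I^2$ and let $\mathcal B\subset\Omega^n$ be the set of bases. Markov's inequality gives $\pi^{\otimes n}(\mathcal B)\ge\frac12$.

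\medskip
{\bf Step 3: Passing to a free action.}
The set $\mathcal B$ is invariant and $G$ acts freely on it. Put $\Phi=f^{\otimes n}1_{\mathcal B}$, so that $\|\Phi\|_1\le1$ and $\|\Phi\|_2^2\ge\alpha^n/2$. Since $0\le\langle sv,v\rangle\le1$,
$$\|sv^{\otimes n}-v^{\otimes n}\|_2^2=2-2\langle sv,v\rangle^n\le n\|sv-v\|_2^2 .$$
Restriction to an invariant set does not increase these norms. Hence $\langle\Delta_S\Phi,\Phi\rangle\le n\theta\alpha^n\le2n\theta\|\Phi\|_2^2$. Jensen's inequality for the spectral measure of $\Phi$ gives
$$\langle e^{-t\Delta_S}\Phi,\Phi\rangle\ge e^{-2n\theta t}\|\Phi\|_2^2\ge\alpha^{3n}/2 .$$
As the action is free, every matrix entry of $e^{-t\Delta_S}$ on $\ell^2(\mathcal B)$ is at most $\max\mu_t=\mu_t(1)$. So the left side is at most $\mu_t(1)\|\Phi\|_1^2$, and $\alpha^{3n}\le2\mu_t(1)$.
\end{proof}

\subsection{The Bourgain--Gamburd method}
Let $G$ be as in Theorem \ref{crit} and put $\bar G=G/Z(G)$. The known Schur multipliers give $|Z(G)|\ll_r1$. We use the following four results.
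\begin{enumerate}
\item[(a)] \cite[Theorem 1]{GL} In every primitive action of $\bar G$, irredundant bases have length at most an integer $I\ll r^8$.
\item[(b)] \cite{LS} There is $\kappa=\kappa(r)\in(0,1)$ such that every non-trivial irreducible complex representation of $G$ has dimension at least $|G|^{3\kappa}$.
\item[(c)] \cite{PS}, see also \cite{BGT}. There is $\tau=\tau(r)>0$ such that every generating set $A$ of $\bar G$ satisfies $A^3=\bar G$ or $|A^3|\gg_r|A|^{1+\tau}$.
\item[(d)] (Weighted Balog--Szemer\'edi--Gowers theorem, \cite[\S4]{BGGT}, \cite[\S1.4]{Tao}.) There is an absolute constant $C_0$ with the following property. Let $\nu$ be a symmetric probability measure on a finite group with $\|\nu*\nu\|_2\ge K^{-1}\|\nu\|_2$, where $K\ge2$. Then there are a set $A$ and an element $x$ such that
$$|A^3|\le K^{C_0}|A|,\qquad K^{-C_0}\le|A|\,\|\nu\|_2^2\le K^{C_0},\qquad\nu(xA)\ge K^{-C_0}.$$
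\end{enumerate}
Let $\bar\mu_t$ be the image of $\mu_t$ in $\bar G$. Put $\psi(t)=-\log\bar\mu_t(1)$, a non-decreasing function, and $\Lambda=(1-\kappa)\log|\bar G|$.

\begin{lem}[flattening]\label{flat}
There are $\eta\in(0,1)$ and $L_0\ge1$, depending only on $r$, such that $L_0\le\psi(t)\le\min\{2t,\Lambda\}$ implies $\psi(2t)\ge(1+\eta)\psi(t)$.
\end{lem}

\begin{proof}
We choose $\eta$ small and then $L_0$ large. Put $\nu=\bar\mu_{t/2}$ and $M=e^{\psi(t)}=\|\nu\|_2^{-2}$. If the conclusion fails, then (d) applies with $K=M^{\eta/2}$. Let $A,x$ be as in (d) and put $E=M^{C_0\eta/2}$.

Suppose first that $A$ lies in a maximal subgroup $H$ of $\bar G$. Then $\bar\mu_t(H)\ge\nu(Hx^{-1})\nu(xH)\ge E^{-2}$. On the other hand $t\ge\frac12\log M$, so (a) and Proposition \ref{subgroups} give $\bar\mu_t(H)\le2M^{-1/(24I^3)}$. This is a contradiction for small $\eta$ and large $M$.

So $A$ generates $\bar G$, and (c) applies. If $A^3=\bar G$, then $|\bar G|\le E^2M\le|\bar G|^{(1-\kappa)(1+C_0\eta)}$, which is false when $C_0\eta\le\kappa$. Otherwise $(M/E)^\tau\le|A|^\tau\ll_rE$, which is again false for small $\eta$ and large $M$.
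\end{proof}

\subsection{Proof of Theorem \ref{crit}}
Note that $L\le\log|G|$, because $\mu_t(1)\ge1/|G|$. For groups of bounded order we have $\lambda(G,S)\gg1$ and there is nothing to prove. So assume that $|G|$ is large in terms of $r$, and in particular that $|Z(G)|\le|G|^\kappa$.

Suppose first that $L_0\le L\le t$ and $\psi(t)\ge L$. We claim that
$$\psi(2^jt)\ge\min\{(1+\eta)^jL,\Lambda\}\qquad\text{for all }j\ge0.$$
Assume this for $j$, and put $t'=2^jt$ and $L'=(1+\eta)^jL\le t'$. If $\psi(t')\ge\min\{(1+\eta)L',\Lambda\}$, the case $j+1$ follows by monotonicity. If not, then $L'\le\psi(t')\le\min\{2t',\Lambda\}$, and it follows from Lemma \ref{flat}.

Take the least $j\ge0$ with $(1+\eta)^jL\ge\log|G|$, and put $T=2^jt$. Then $T\le2t(\log|G|/L)^{1+\sigma}$, where $1+\sigma=\log2/\log(1+\eta)$. We now use the multiplicity argument of \cite{SX}. The eigenspace of $\lambda=\lambda(G,S)$ is invariant under right translations, so by (b) it has dimension at least $|G|^{3\kappa}$. Therefore
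$$|G|^{3\kappa}e^{-T\lambda}\le|G|\,\mu_T(1)\le|G|e^{-\Lambda}\le|G|^{2\kappa}.$$
It follows that
\begin{equation}\label{gap}
\lambda\ge\frac{\kappa\log|G|}T\ge\frac\kappa2\,\frac Lt\Big(\frac L{\log|G|}\Big)^\sigma .
\end{equation}

Next we show that $\psi$ reaches $L_0$ in bounded time. Let $R=\lceil2e^{L_0}\rceil\le|\bar G|$ and $u=R^3$. The ball of radius $R$ in $\bar G$ has at least $R$ elements, so it contains some $x$ with $\bar\mu_u(x)\le1/R$. Applying Cauchy--Schwarz along a shortest path from $1$ to $x$ gives
$$|\bar\mu_u(1)-\bar\mu_u(x)|^2\le R\,\langle\Delta_S\bar\mu_u,\bar\mu_u\rangle\le R\sup_{y\ge0}ye^{-2uy}\le R^{-2}.$$
So $\bar\mu_u(1)\le2/R$ and $\psi(u)\ge L_0$. Now \eqref{gap} gives $\lambda\gg_r(\log|G|)^{-\sigma}$, which is the first assertion.

Finally let $0<L\le t$ and $\mu_t(1)\le e^{-L}$. Then $\psi(t)\ge L-\log|Z(G)|$. If $L\ge2L_0+2\log|Z(G)|$, apply \eqref{gap} with $L/2$ in place of $L$. Otherwise $L\ll_r1$, and the second assertion follows from the first because $L/t\le1$. \qed

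\subsection{Girth and super-strong approximation}

\begin{proof}[Proof of Corollary \ref{girth}]
If $g<40$, use the first bound in Theorem \ref{crit}. Otherwise put $t=g/10$. By Kesten's bound and \eqref{tail} with $m=2$,
$$\mu_t^{(a,b)}(1)\le e^{-t/2}+e^{-t}\le e^{-t/4}.$$
By \eqref{compare} we may apply Theorem \ref{crit} at time $2\ell^2t$ with $L=t/4$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{ssa}]
We may discard finitely many primes, and so assume that $\GG(\FF_\frakp)$ is quasisimple. By the Tits alternative, $\Gamma$ contains a free pair $a,b$. If $w$ is a non-trivial word of length $g$, then some entry $z$ of $w(a,b)-1$ is non-zero, and its logarithmic height is $O_\Gamma(g)$. If $z$ vanishes modulo $\frakp$, the product formula gives $\log|\FF_\frakp|\ll_\Gamma g$. Since $\log|\GG(\FF_\frakp)|\le d^2\log|\FF_\frakp|$, Corollary \ref{girth} applies with $g\gg_\Gamma\log|\GG(\FF_\frakp)|$.
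\end{proof}

\section{Uniform expansion at almost all primes}\label{sec-primes}

Every finite simple group of Lie type of rank at most $r$ in characteristic $p$ is an irreducible subgroup of $\SL_d(\FF_p^{\al})$ for some $d\le d_0(r)$. To see this, take a non-trivial composition factor of the Lie algebra of the ambient adjoint group. In this section and the next we fix such embeddings. We choose the constants $N(d),J,t_0,C_1$ of Section \ref{bad} to work for all $d\le d_0$, with $t_0,C_1\ge1$. We let $\calP_t$ be the union over $d\le d_0$ of the sets in Proposition \ref{count}, and enlarge $C_1$ so that still $|\calP_t|\le e^{C_1t}$.

\begin{proof}[Proof of Theorem \ref{primes}]
We use Proposition \ref{count} with $m=2$. Put $t_p=\lfloor\delta\log p/(2C_1)\rfloor$ and
$$\calP=\{p\mid t_p\ge t_0\text{ and }p\in\calP_{t_p}\}.$$
With $T=\delta\log X/(2C_1)$, the number of $p\le X$ in $\calP$ is at most $Te^{C_1T}\le e^{2C_1T}=X^\delta$.

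Let $p\notin\calP$, let $G=G(p^k)$, and let $A\ni1$ generate $G$. Choose a minimal generating subset $S\subset A$. By \cite[Theorem 2]{Ha}, $|S|\le10^5(r+\omega(k))^{10}\ll_rk^{10}$. By \eqref{cheeger} it is thus enough to prove that
\begin{equation}\label{goal}
\lambda(G,S)\gg_r(\delta/k)^C,
\end{equation}
where $C$ is the constant of Theorem \ref{crit}. If $t_p<t_0$ or $|G|\le J!$, then $\log|G|\ll_rk/\delta$, and \eqref{goal} follows from the first bound of that theorem. So assume that $t_p\ge t_0$ and $|G|>J!$.

We find a short non-degenerate pair by linearization, as in \cite[Lemma 3.1]{BB1}. The group $G$ is $2$-generated \cite{St}, so by (N2) some $g_i$ is not identically zero on $G\times G$. Let $\rho$ be the sum of the tensor powers of the standard representation of orders $0,\dots,\deg g_i$. Then $g_i(x,y)$ is a linear function of $\rho(x)\otimes\rho(y)$. The span of the matrices $\rho(w)$, $|w|\le j$, grows strictly with $j$ until it equals the span of $\rho(G)$. So it does so by $j=\ell:=(\dim\rho)^2\ll_r1$. Hence there are $a,b\in G$ of length at most $\ell$ with $g_i(a,b)\neq0$.

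The pair $(a,b)$ need not generate $G$. But it is non-degenerate and $p\notin\calP_{t_p}$, so it is not $t_p$-slow. By \eqref{compare},
$$\mu^S_{2\ell^2t_p}(1)\le e^{-\gamma t_p}.$$
Theorem \ref{crit} gives $\lambda(G,S)\gg_r(t_p/\log|G|)^C$. Since $t_p\gg_r\delta\log p$ and $\log|G|\ll_rk\log p$, this proves \eqref{goal}.
\end{proof}

\section{Proof of the dimension zero theorem}

We prove Theorem \ref{dim0}, using Proposition \ref{count} for $m$-tuples. Let $C$ be the constant of Theorem \ref{crit}. We choose $C_2$ large, then $Q$ large, then $c>0$ small, all in terms of $r$ and $m$. Put
$$\eps=c\,\delta^{2C},\qquad t=\lfloor\delta\log X/C_2\rfloor .$$
Let $S$ be a generating $m$-tuple of $G=G(q)$, with $q\le X$, that is not $\eps$-expanding. By \eqref{cheeger}, $\lambda(G,S)<4m\eps$.

\medskip
{\bf Step 1: The field is large.}
The first bound of Theorem \ref{crit} gives $C^{-1}(\log|G|)^{-C}<4mc\,\delta^{2C}$. For small $c$ this forces $\delta^2\log q\ge Q$. For large $Q$ we deduce that $t\ge t_0$, that $|G|>\max\{J!,d_0!\}$, and that
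$$\log q\le(\delta\log X)^2/Q\le(2C_2t)^2/Q\le t^2 .$$

\medskip
{\bf Step 2: The tuple is slow.}
If $S$ were not $t$-slow, Theorem \ref{crit} would give
$$\lambda(G,S)\ge C^{-1}\gamma\,(\gamma t/\log|G|)^C\gg_r(\delta/C_2)^C .$$
For small $c$ this contradicts $\lambda(G,S)<4m\eps$. So $S$ is $t$-slow, and it is non-degenerate by (N2).

\medskip
{\bf Step 3: Counting.}
By Proposition \ref{count}, there are at most $e^{C_1t}$ possibilities for the characteristic. For each of them there are at most $d_0e^{C_1t}$ possibilities for $d$ and the $\GL_d$-conjugacy class of $S$. These data determine the kernel of $F_m\to G$, hence the group $G$ and the $\Aut(G)$-orbit of $S$. Each orbit consists of at most $|\Out(G)|\ll_r\log q\le t^2$ conjugacy classes. The total is $O_r(t^2e^{2C_1t})$. If $C_2$ was chosen large enough, this is at most $e^{C_2t}\le X^\delta$. \qed

\section{Failure of uniform expansion}

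A large minimal generating set provides a Lipschitz function with large variance. Expansion forbids this, by the concentration argument of Alon and Milman \cite{AM}.

\begin{prop}\label{minimal}
Let $S$ be a generating set of a finite group $G$, no proper subset of which generates $G$. If $S$ is $\eps$-expanding with $0<\eps\le1$, then $\eps^2|S|\le27$.
\end{prop}

\begin{proof}
For $s\in S$, the subgroup $H_s=\langle S\setminus\{s\}\rangle$ has index $n_s\ge2$. Let $f_s$ be the indicator function of a union of $\lfloor n_s/2\rfloor$ cosets $H_sg$. For the uniform measure on $G$, its mean lies in $[\frac13,\frac12]$, so its variance is at least $\frac29$. By averaging over signs, we can choose $f=\sum_s\pm f_s$ with variance at least $2|S|/9$.

Left multiplication by $s^{\pm1}$ changes only the term $f_s$. So $f$ is integer-valued, and $|f(ag)-f(g)|\le1$ for all $a\in A=\{1\}\cup S\cup S^{-1}$ and $g\in G$.

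Let $M\in\ZZ$ be a median of $f$, and put $B_j=\{f\ge M+j\}$ for $j\ge1$. Then $|B_1|\le|G|/2$ and $AB_{j+1}\subset B_j$. Hence \eqref{expand} gives $|B_j|\le\frac12(1+\eps)^{1-j}|G|$. The same holds for the sets $\{f\le M-j\}$. Therefore
$$\frac{2|S|}9\le\frac1{|G|}\sum_{g\in G}(f(g)-M)^2\le\sum_{j\ge1}(2j-1)(1+\eps)^{1-j}=\frac{(1+\eps)(2+\eps)}{\eps^2}\le\frac6{\eps^2}.\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{false}]
The group $G=G(p^k)$ has even order, so $\eps\le1$. By Proposition \ref{minimal} it is enough to find a minimal generating set with at least $\omega(k)$ elements. We recall the construction from \cite{WS,Ha}.

Write $k=k_1\cdots k_m$ as a product of $m=\omega(k)$ coprime prime powers, and let $z_i$ generate $\FF_{p^{k_i}}^\times$. In the usual notation for Chevalley groups, let $S_0$ consist of the elements $x_\alpha(1)$ and $h_\alpha(z_i)$, for all roots $\alpha$ and all $i\le m$. We have $h_\alpha(z)x_\alpha(u)h_\alpha(z)^{-1}=x_\alpha(z^2u)$. So $\{u\mid x_\alpha(u)\in\langle S_0\rangle\}$ is an additive group that contains $1$ and is stable under multiplication by every $z_i^2$. Each element of a finite field is a sum of two squares, so $\FF_p[z_i^2]=\FF_{p^{k_i}}$ and $\FF_p[z_1^2,\dots,z_m^2]=\FF_{p^k}$. Hence $\langle S_0\rangle$ contains all root subgroups, and $S_0$ generates $G$.

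Let $H_i<G$ be the proper subgroup generated by the root elements over $\FF_{p^{k/k_i}}$. Each element of $S_0$ lies outside at most one of $H_1,\dots,H_m$, while a generating set has an element outside each of them. So every minimal generating subset of $S_0$ has at least $m$ elements.
\end{proof}

\noindent\emph{Example.} In $\PSL_2(p^k)$, the $\omega(k)+2$ matrices
$$\begin{pmatrix}1&1\\0&1\end{pmatrix},\qquad\begin{pmatrix}1&0\\1&1\end{pmatrix},\qquad\begin{pmatrix}z_i&0\\0&z_i^{-1}\end{pmatrix}\quad(1\le i\le\omega(k))$$
generate the group, by the same argument. For $k$ the product of the first $m$ primes, a generating subset of them has expansion at most $\sqrt{27/m}$.

\begin{thebibliography}{99}
\bibitem{AM} N. Alon and V. Milman, \emph{$\lambda_1$, isoperimetric inequalities for graphs, and superconcentrators}, J. Combin. Theory Ser. B 38 (1985).
\bibitem{BB1} O. Becker and E. Breuillard, \emph{Uniform spectral gaps, non-abelian Littlewood--Offord and anti-concentration for random walks}, arXiv:2512.15364.
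\bibitem{BB2} O. Becker and E. Breuillard, \emph{Uniform expansion in finite groups of Lie type}, arXiv:2608.00755.
\bibitem{BG} J. Bourgain and A. Gamburd, \emph{Uniform expansion bounds for Cayley graphs of $\SL_2(\FF_p)$}, Ann. of Math. 167 (2008).
\bibitem{Bra} H. Bradford, \emph{Expansion, random walks and sieving in $\SL_2(\FF_p[t])$}, arXiv:1501.03199.
\bibitem{Br} E. Breuillard, \emph{A strong Tits alternative}, arXiv:0804.1395.
\bibitem{ICM} E. Breuillard, \emph{Diophantine geometry and uniform growth of finite and infinite groups}, Proc. ICM, Seoul, 2014.
\bibitem{BrG} E. Breuillard and A. Gamburd, \emph{Strong uniform expansion in $\SL(2,p)$}, Geom. Funct. Anal. 20 (2010).
\bibitem{BGGT} E. Breuillard, B. Green, R. Guralnick and T. Tao, \emph{Expansion in finite simple groups of Lie type}, J. Eur. Math. Soc. 17 (2015).
\bibitem{BGT} E. Breuillard, B. Green and T. Tao, \emph{Approximate subgroups of linear groups}, Geom. Funct. Anal. 21 (2011).
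\bibitem{EMO} A. Eskin, S. Mozes and H. Oh, \emph{On uniform exponential growth for linear groups}, Invent. Math. 160 (2005).
\bibitem{GL} N. Gill and M. Liebeck, \emph{Irredundant bases for finite groups of Lie type}, Pacific J. Math. 322 (2023); arXiv:2212.07853.
\bibitem{Ha} S. Harper, \emph{The maximal size of a minimal generating set}, Forum Math. Sigma 11 (2023); arXiv:2303.09509.
\bibitem{He} J. Heintz, \emph{Definability and fast quantifier elimination in algebraically closed fields}, Theoret. Comput. Sci. 24 (1983).
\bibitem{Ke} H. Kesten, \emph{Symmetric random walks on groups}, Trans. Amer. Math. Soc. 92 (1959).
\bibitem{Ko} J. Koll\'ar, \emph{Sharp effective Nullstellensatz}, J. Amer. Math. Soc. 1 (1988).
\bibitem{LS} V. Landazuri and G. Seitz, \emph{On the minimal degrees of projective representations of the finite Chevalley groups}, J. Algebra 32 (1974).
\bibitem{LSG} B. Longo and A. Salehi Golsefidy, \emph{Towards super-approximation in positive characteristic}, arXiv:1908.07014.
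\bibitem{LW} A. Lubotzky and B. Weiss, \emph{Groups and expanders}, in Expanding graphs, DIMACS Ser. 10, Amer. Math. Soc., 1993.
\bibitem{Pi} R. Pink, \emph{Strong approximation for Zariski dense subgroups over arbitrary global fields}, Comment. Math. Helv. 75 (2000).
\bibitem{PS} L. Pyber and E. Szab\'o, \emph{Growth in finite simple groups of Lie type}, J. Amer. Math. Soc. 29 (2016).
\bibitem{SGV} A. Salehi Golsefidy and P. Varj\'u, \emph{Expansion in perfect groups}, Geom. Funct. Anal. 22 (2012).
\bibitem{SX} P. Sarnak and X. Xue, \emph{Bounds for multiplicities of automorphic representations}, Duke Math. J. 64 (1991).
\bibitem{St} R. Steinberg, \emph{Generators for simple groups}, Canad. J. Math. 14 (1962).
\bibitem{Tao} T. Tao, \emph{Expansion in finite simple groups of Lie type}, Grad. Stud. Math. 164, Amer. Math. Soc., 2015.
\bibitem{We} B. Wehrfritz, \emph{Infinite linear groups}, Springer, 1973.
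\bibitem{Wei} B. Weisfeiler, \emph{Strong approximation for Zariski-dense subgroups of semi-simple algebraic groups}, Ann. of Math. 120 (1984).
\bibitem{WS} J. Whiston and J. Saxl, \emph{On the maximal size of independent generating sets of $\PSL_2(q)$}, J. Algebra 258 (2002).
\end{thebibliography}

\end{document}
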